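\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SN}{\mathbb{S}_N}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[The activated relaxation time of spherical spin glasses]{The activated relaxation time of spherical spin glasses at the dynamical transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Below the dynamical temperature $T_d$, the equilibrium Langevin dynamics of a spherical spin glass is expected to remain in one state for a time exponential in the dimension, and then to forget its starting point. We prove this near $T_d$ and compute the exponent. For mixed models with a non-degenerate discontinuous transition, the exponent is asymptotic to an explicit multiple of $(T_d-T)^{3/2}$, strictly larger than the replica symmetric Franz--Parisi barrier. For an open set of mixtures we obtain its exact value on an interval of temperatures. The pure $p$-spin models are exceptional: the multiple is infinite, and the exponent lies between $c(T_d-T)^{5/4}$ and $C(T_d-T)$.
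\end{abstract}

\maketitle

\section{Introduction}

Let $\nu(q)=\sum_{p\ge2}\gamma_p^2q^p$ be a polynomial of degree at least $3$. The spherical spin glass with mixture $\nu$ is the random function
\begin{equation}
H_N(x)=\sum_p\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^NJ_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\SN=\mathbb{S}^{N-1}(\sqrt N),
\end{equation}
with independent standard normal couplings. Its covariance is $N\nu(R(x,y))$, where $R(x,y)=\langle x,y\rangle/N$. The model is \emph{pure} if $\nu(q)=q^p$, up to a constant factor.

The wells of the pure landscape are by now well understood. Their number was computed in \cite{ABC,Sub1}. Subag and Zeitouni \cite{SZ} showed that the depths of the lowest ones form a Poisson process, as in the random energy model, and Subag \cite{Sub2} showed that these wells carry the Gibbs measure at low temperature. Such results do not say how long it takes to pass from one well to another. This is the problem of activated dynamics, and it is the subject of the present paper.

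Let $G$ be the Gibbs measure on $\SN$, with density proportional to $e^{-\beta H_N}$. Let $P_t=e^{tL}$ be the Langevin semigroup, where $L=\Delta-\beta\nabla H_N\cdot\nabla$. We study the equilibrium correlation function
\[
C_N(t)=\iint R(x,y)\,P_t(x,dy)\,G(dx).
\]
By reversibility it is non-negative and non-increasing. The dynamical and static inverse temperatures are
\begin{align*}
\beta_d&=\inf\{\beta>0:\ \beta^2(1-q)\nu'(q)>q\text{ for some }q\in(0,1)\},\\
\beta_c&=\inf\{\beta>0:\ \beta^2\nu(q)+q+\log(1-q)>0\text{ for some }q\in(0,1)\}.
\end{align*}
For $\beta\in(\beta_d,\beta_c)$ one expects $C_N$ to stay on a plateau up to a time $e^{NB(\beta)}$ and then to fall to zero \cite{CHS,FP}. We wish to find $B(\beta)$.

Write $\xi=\beta^2\nu$, and consider the following condition on $\beta$.
\begin{itemize}
\item[(W)] The function $\xi''(q)(1-q)^2-1$ is negative at $q=0$ and has exactly two zeros $q_a<q_b$ in $[0,1]$, both simple.
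\end{itemize}
We call $\beta$ \emph{regular} if $\beta\in(\beta_d,\beta_c)$ and (W) holds. In that case the equation $q=(1-q)\xi'(q)$ has exactly two positive solutions $q_-$ and $q_+$, and $q_a<q_-<q_b<q_+$. The larger one is the Edwards--Anderson parameter.

Our main assumption is that (W) holds at $\beta_d$. It describes a non-degenerate discontinuous transition. By log-concavity it holds for the pure models and for all mixtures of $q^p$ and $q^{p+1}$, $p\ge3$. Under this assumption every $\beta$ slightly larger than $\beta_d$ is regular. Let $q_d$ be the value of $q_b$ at $\beta_d$, and set
\[
\epsilon=\frac{\beta^2}{\beta_d^2}-1,\qquad\lambda=\frac12\beta_d^2\,\nu'''(q_d)(1-q_d)^3 .
\]
The number $\lambda$ is the exponent parameter of mode-coupling theory. We will see that $\lambda\in[\frac12,1)$, with $\lambda=\frac12$ exactly for the pure models.

For $s\in(0,1)$ define
\begin{gather}
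\chi(s)=\min\big\{1-s,\ \xi''(s)^{-1/2}\big\},\qquad r(s)=\sqrt{s-\chi(s)^2\xi'(s)},\label{eq:chi}\\
V(s)=\xi(r(s))+\chi(s)\xi'(s)+\frac12\log(1-s)+\int_s^1\Big(\chi(q)-\frac{\chi(q)^2}{2(1-q)}\Big)\xi''(q)\,dq.\label{eq:V}
\end{gather}
Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $\nu$ is not pure and that (W) holds at $\beta_d$. For small $\epsilon>0$, let $s_*$ be the largest critical point of $V$ below $q_b$, and set $B(\beta)=V(q_+)-V(s_*)$. There is a constant $K=K(\nu)\ge0$ such that, for all small $\epsilon>0$, in probability,
\begin{equation}\label{eq:cutoff}
\lim_{N\to\infty}C_N(e^{bN})=\begin{cases}q_+,&0<b<B(\beta)-K\epsilon^{5/2},\\ 0,&b>B(\beta).\end{cases}
\end{equation}
As $\epsilon\downarrow0$,
\begin{equation}\label{eq:B}
B(\beta)=\frac13\left(1+\sqrt{\frac{\lambda}{2\lambda-1}}\right)\frac{(q_d\,\epsilon)^{3/2}}{\sqrt{1-\lambda}}+O(\epsilon^2).
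\end{equation}
If $(\nu'')^{-1/2}$ is concave near $q_d$, then one may take $K=0$.
\end{thm}

Let $T_N(u)=\inf\{t:C_N(t)\le u\}$ be the relaxation time. Since $C_N$ is monotone, we obtain the following.

\begin{cor}\label{cor:time}
In the setting of Theorem \ref{thm:main}, for every $u\in(0,q_+)$ and $\eta>0$,
\[
\lim_{N\to\infty}\P\Big\{B(\beta)-K\epsilon^{5/2}-\eta\le\frac1N\log T_N(u)\le B(\beta)+\eta\Big\}=1 .
\]
In the concave case, $\frac1N\log T_N(u)\to B(\beta)$ in probability, for all $\beta$ in an interval $(\beta_d,\beta_1)$.
\end{cor}

\begin{rem*}
The concave case contains an open set of mixtures. An example is $\nu(q)=q^3+\frac1{160}(\frac{15}8)^7q^{10}$. Here $\nu''(q)(1-q)^2$ is unimodal, $q_d=\frac8{15}$, $\lambda=\frac7{10}$, and $2\nu''\nu''''=\frac54\cdot3(\nu''')^2$ at $q_d$.
\end{rem*}

The replica symmetric computation of the Franz--Parisi barrier gives \eqref{eq:B} with the bracket replaced by $2$. The true constant is thus strictly larger, and it diverges as $\lambda\downarrow\frac12$. For the pure models the power $3/2$ is itself wrong.

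\begin{thm}\label{thm:pure}
Let $\nu(q)=q^p$ with $p\ge3$. For every $\beta\in(\beta_d,\beta_c)$ and all small $b>0$, $C_N(e^{bN})\to q_+$ in probability. There are $c,C>0$ such that, for all small $\epsilon>0$, in probability,
\[
\lim_{N\to\infty}C_N(e^{bN})=\begin{cases}q_+,&0<b<c\,\epsilon^{5/4},\\0,&b>C\epsilon.\end{cases}
\]
\end{thm}

We do not determine the correct power in Theorem \ref{thm:pure}, and we do not treat $\beta\ge\beta_c$.

\subsection*{Barriers in earlier work}

The transition at $\beta_d$ was identified by Crisanti, Horner and Sommers \cite{CHS}. Franz and Parisi \cite{FP} introduced the free energy of the points at a given overlap with a Gibbs sample, and its barrier is the usual estimate for $B(\beta)$. Barrat, Franz and Parisi \cite{BFP} found that replica symmetry is broken in part of this potential. Whether the dynamics can really cross at the cost given by a static barrier has remained unclear, even at the physics level of rigor. The pure model has been studied through counts of saddles \cite{RBC}, path integrals \cite{Rizzo} and rare trajectories \cite{CFMRZ}. The last paper places the point of no return in the part of the potential where replica symmetry is broken, and reviews the open problem.

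On the rigorous side, Dembo and Subag \cite{DS} derived the limiting equilibrium dynamics at bounded times. Exponentially small spectral gaps were proved by Gheissari and Jagannath \cite{GJ} and by Ben Arous and Jagannath \cite{BJ}. The closest work to ours is that of El Alaoui, Montanari and Sellke \cite{EMS1}. They used the Franz--Parisi potential to prove that $C_N$ has an exponentially long plateau, for pure models with $p$ large and $\beta$ above a large constant. Auffinger, El Alaoui and Sellke \cite{AES} proved shattering for mixed models near $\beta_c$. These results bound the relaxation time from below, with exponents that are not claimed to be sharp. An exact exponent was obtained in \cite{GGY} for the spiked matrix model, which has a single barrier. To our knowledge, no matching bounds were known in a phase with exponentially many states, nor any upper bound on the exponent that vanishes at $\beta_d$.

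\subsection*{Method of proof: plateaus and transport}

Both theorems follow from a two-sided estimate that holds at every regular $\beta$. For $h\ge0$ set
\begin{equation}\label{eq:U}
U_h(q)=\tfrac12\big[\xi(1)+\xi(q)+h(1+q)+q+\log(1-q)\big],\qquad U=U_0(q_+)=V(q_+).
\end{equation}
For $s\in[q_a,q_b]$ let $\chi_s$ be the least concave majorant of $\chi$ on $[s,q_b]$, and set
\begin{equation}\label{eq:Vplus}
V^+(s)=V(s)+\frac12\int_s^{q_b}\frac{\big(\chi_s(q)\sqrt{\xi''(q)}-1\big)^2}{\chi_s(q)}\,dq .
\end{equation}
The number $U$ is the free energy of the state containing a Gibbs sample. The free energy of the points at overlap $r(s)$ with the sample lies between $V(s)$ and $V^+(s)$. Define
\begin{align*}
B_-&=U-\min\Big\{U_0(q_-),\ \min_{[q_a,q_b]}V^+\Big\},\\
B_+&=\inf\Big\{U-\min_{[s_0,q_+]}V:\ s_0\in(0,q_+),\ V(s_0)>U\Big\},
\end{align*}
with $\inf\emptyset=\infty$. Since $U_0$ increases on $[q_-,q_+]$, we have $B_->0$.

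\begin{thm}\label{thm:sandwich}
Let $\beta$ be regular. In probability, $C_N(e^{bN})\to q_+$ if $0<b<B_-$, and $C_N(e^{bN})\to0$ if $b>B_+$.
\end{thm}

The proof has two main ingredients. The first says that the plateau equation of mode-coupling theory remains valid on exponential time scales. Let $\Phi_k(x)=(x/\sqrt N)^{\otimes k}$, and let $\mathfrak m_k$ be the spectral measure of $-L$ associated with $\Phi_k$, averaged over the disorder. We call $t=t_N\to\infty$ a \emph{plateau sequence} if
\begin{equation}\label{eq:plateau}
\lim_{N\to\infty}\mathfrak m_k\big([1/(Mt),M/t]\big)=0\quad\text{for all }k,M\ge1 .
\end{equation}
For $0<b_1<b_2$, the range $[e^{b_1N},e^{b_2N}]$ contains a diverging number of times $t$ with disjoint windows $[1/(Nt),N/t]$. Applying the pigeonhole principle to $\sum_k2^{-k}\mathfrak m_k$, we see that it contains a plateau sequence.

Given $t$, sample $\sigma^0$ from $G$, and then sample $\sigma^1,\sigma^2$ independently from $P_t(\sigma^0,\cdot)$. Write $R_{ij}=R(\sigma^i,\sigma^j)$, and let $\cG$ be the $\sigma$-field generated by $H_N$ and $\sigma^0$.

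\begin{prop}\label{prop:plateau}
Let $\beta$ be regular and let $t$ be a plateau sequence. There are $\cG$-measurable $Q\in[0,1]$ and $\be\in\SN$ for which the following hold, with errors tending to $0$ in probability.
\begin{enumerate}
\item $|R_{01}|$, $|R_{12}|$ and $R(\sigma^1,\be)^2$ are all equal to $Q+o(1)$. The laws of $R_{01}$ and $R_{12}$ have the same limits.
\item $R(\sigma^1,v)=R(\sigma^1,\be)R(\be,v)+o(1)$ for $v=\sigma^2$, and for any $\cG$-measurable $v$ with $R(v,v)\le1$.
\item The distance from $Q$ to $\{0,q_-,q_+\}$ is $o(1)$.
\end{enumerate}
\end{prop}

The second ingredient says that a trapped dynamics fills its whole state, and that it cannot remain trapped beyond time $e^{B_+N}$.

\begin{prop}\label{prop:transport}
Let $\beta$ be regular and $0<b_1<b_2$. There is a plateau sequence $t\in[e^{b_1N},e^{b_2N}]$ with the following properties. Let $\pi$ be the density of $P_t(\sigma^0,\cdot)$ with respect to the uniform probability measure, and let $A=\{Q>q_-/2\}$.
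\begin{enumerate}
\item For every $\eta>0$, $\P\big(A\cap\{|\frac1N\log\pi(\sigma^1)-\xi(1)+U|>\eta\}\big)\to0$.
\item If $b_1>B_+$, then $\P(A)\to0$.
\end{enumerate}
\end{prop}

For the proof we build a finite chain of random points with small steps, starting at $\sigma^1$. It first spreads over the state and then crosses the barrier, and we control the energy and the entropy of each point. At exponential times the density of $P_t(\sigma^0,\cdot)$ relative to $G$ has an exponentially small Dirichlet form, so it is almost constant along the chain. Past the barrier this would give it total mass larger than one. Hence the dynamics has left the state, and Proposition \ref{prop:plateau} then forces complete decorrelation.

Several of the tools are borrowed. We pass to a planted model as in \cite{AC,EMS1}. One step of Proposition \ref{prop:plateau} is an identity of Ghirlanda--Guerra type \cite{GG}. The points of the chain are generated by a Gaussian conditioning scheme in the style of Bolthausen \cite{Bolt}. Their energies are those of the optimization algorithms of \cite{Sub3,EMS2,HS}, and the injected noise plays the role it has in algorithmic stochastic localization \cite{EMS3}.

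\subsection*{Structure of the paper}

Section \ref{sec:notation} fixes notation. Section \ref{sec:calculus} deduces Theorems \ref{thm:main} and \ref{thm:pure} from Theorem \ref{thm:sandwich}. Section \ref{sec:aux} states two static lemmas and proves Theorem \ref{thm:sandwich} from the two propositions. These are proved in Sections \ref{sec:plateau} and \ref{sec:transport}. Section \ref{sec:points} constructs the random points, and an appendix contains a heat kernel bound.

\section{Notation}\label{sec:notation}

We write $H=-\beta H_N$, so that $H$ has covariance $N\xi(R)$ and $G(dx)=Z^{-1}e^{H(x)}dx$. Here $dx$ is the uniform probability measure on $\SN$. The part of $H$ of degree $p$ is $H_p$, and $a_p=\beta^2\gamma_p^2$. We use $|\cdot|$ for Euclidean norms of vectors and tensors, and $\|x\|=|x|/\sqrt N$. The spherical gradient is $\nabla$ and the Euclidean gradient is $D$.

Constants $C$ depend only on $\nu$ and $\beta$, and in Section \ref{sec:calculus} only on $\nu$. Exponents $c>0$ may depend on all fixed parameters. A statement holds \emph{w.h.p.\ on $A$} if the probability that $A$ occurs and the statement fails tends to $0$.

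By standard bounds on norms of Gaussian tensors, with probability $1-e^{-cN}$,
\begin{equation}\label{eq:bounded}
|H(x)|\le CN,\quad\|DH(x)\|\le C,\quad|D^2H(x)|_{\rm op}\le C\qquad\text{for all }\|x\|\le2 .
\end{equation}
The corresponding normalized suprema have bounded moments. Whenever we argue with high probability, we assume \eqref{eq:bounded}.

We use the Crisanti--Sommers formula \cite{Tal,Chen}. Let $\zeta$ be a polynomial with non-negative coefficients and $\zeta(0)=0$; a linear term is allowed. If $X$ is a centered Gaussian field on $\SN$ with covariance $N\zeta(R)$, then
\begin{equation}\label{eq:CS}
\lim_{N\to\infty}\frac1N\E\log\int e^{X}dx=\inf_\kappa\frac12\Big[\kappa(0)\zeta'(0)+\int_0^1\kappa\,\zeta''\,dq+\int_0^{\hat q}\frac{dq}{\kappa}+\log(1-\hat q)\Big].
\end{equation}
The infimum is over concave non-increasing $\kappa$ on $[0,1]$ that equal $1-q$ on some interval $[\hat q,1]$, $\hat q<1$. For $\zeta=\xi$ and $\beta<\beta_c$ its value is $\xi(1)/2$ \cite{Tal}. Hence $Z=e^{o(N)}\E Z$ in probability.

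Let $\sigma$ be a sample from $G$, and let $g$ be an independent standard Gaussian vector in $\R^N$. The \emph{planted law} $\bar\P$ has density $Z/\E Z$ with respect to $\P$. Under $\bar\P$, the point $\sigma$ is uniform and
\begin{equation}\label{eq:planted}
H(x)=H'(x)+N\xi(R(x,\sigma)),
\end{equation}
where $H'$ is independent of $\sigma$ and has the original law of $H$. We call an event \emph{typical} if its complement has $\bar\P$-probability at most $e^{-cN}$. The event may involve $H$, $\sigma$ and further independent randomness. Since $\bar\P(E^c)=\E[\P(E^c|H)Z/\E Z]$, a typical event $E$ satisfies
\begin{equation}\label{eq:transfer}
\P(E^c\,|\,H)\le e^{-cN/2}\quad\text{w.h.p.\ under }\P .
\end{equation}
For example, \eqref{eq:bounded} and $\{|H_p(\sigma)/N-a_p|\le\eta\}$ are typical. In particular $H(\sigma)/N\to\xi(1)$.

Finally, a random point $X\in\SN$ \emph{has free energy at least $f$ on an event $E$} if
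\begin{equation}\label{eq:fe}
\P(X\in dx,\ E\,|\,\cG)\le e^{H(x)-Nf}dx .
\end{equation}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:pure}, assuming Theorem \ref{thm:sandwich}}\label{sec:calculus}

Write $\xi=(1+\epsilon)\xi_d$ and $m=1-q_d$. By (W) and the definition of $\beta_d$, the function $\xi_d'(q)-q/(1-q)$ is negative on $(0,1)$ except for a double zero at $q_d$. Its derivative at $0$ is negative. Integrating, we see that $\beta_d<\beta_c$, and also that
\[
\xi_d'(q_d)=q_d/m,\qquad\xi_d''(q_d)=m^{-2},\qquad\xi_d'''(q_d)=2\lambda m^{-3}.
\]
Since $q_d$ is a simple zero in (W), we have $\lambda<1$ and $q_b=q_d+O(\epsilon)$. Let $Y$ take the value $p-1$ with probability proportional to $p\gamma_p^2q_d^{p-1}$. Then $\E Y=1/m$ and $\E Y(Y-1)=2\lambda q_d/m^2$. Thus $\operatorname{Var}Y=(2\lambda-1)q_d/m^2$, so $\lambda\ge\frac12$, with equality exactly in the pure case. Set
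\[
\mathsf a=\epsilon q_d/m,\qquad c_+=(1-\lambda)/m^3,\qquad c_-=c_+(2\lambda-1)/\lambda .
\]

The function $r$ is positive and increasing, and $r(q_+)=q_+$. Note that $\chi\xi'=\sqrt{(s-r^2)\xi'(s)}$. Regard \eqref{eq:V}, written in this way, as a function of the two variables $r$ and $s$. At $r=r(s)$ its partial derivative in $s$ is $\frac12(1-\chi^2\xi'')(\frac1\chi-\frac1{1-s})=0$. Hence
\begin{equation}\label{eq:dV}
\frac{dV}{dr}=\xi'(r)-\frac{r}{\chi(s)},\qquad r=r(s).
\end{equation}

\subsection*{The range $s\in[q_b,q_+]$}
Taylor expansion gives $2U_0'(q_d+y)=\mathsf a-c_+y^2+O(\epsilon|y|+|y|^3)$. Therefore
\[
U-U_0(q_b)=\frac{\mathsf a^{3/2}}{3\sqrt{c_+}}+O(\epsilon^2).
\]
On $[q_b,q_+]$ we have $\chi=1-s$. Put $z=(1-s)\xi'(s)-s=O(\epsilon)$. Then $r^2-s^2=-(1-s)z$ and $V(s)-U_0(s)=\xi(r)-\xi(s)+z/2=O(z^2)$. As $U_0$ increases on this range,
\begin{equation}\label{eq:inner}
U-V(q_b)=\frac{\mathsf a^{3/2}}{3\sqrt{c_+}}+O(\epsilon^2),\qquad\min_{[q_b,q_+]}V\ge V(q_b)-O(\epsilon^2).
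\end{equation}

\subsection*{The range $s\in[q_a,q_b]$}
Here $r^2=s-\xi_d'(s)/\xi_d''(s)$ does not depend on $\epsilon$. It equals $q_d^2$ at $s=q_d$, where $dr/ds=\lambda$. Regard $u=\xi_d'(r)/r$ and $v=\sqrt{\xi_d''(s)}$ as functions of $r$. By \eqref{eq:dV},
\[
\frac{dV}{dr}=r\big[(1+\epsilon)u-\sqrt{1+\epsilon}\,v\big].
\]
Differentiating gives $v'=rv^3/\xi_d'(s)$. At $r=q_d$ we find $u=v=1/m$, $u'=v'=1/m^2$, and
\[
u''=\frac{2\lambda-2+2q_d}{q_dm^3},\qquad v''=\frac{1+2q_d-1/\lambda}{q_dm^3},\qquad\text{so that}\quad q_d(u''-v'')=-c_- .
\]
Hence, with $y=r-q_d$,
\begin{equation}\label{eq:outer}
2\,\frac{dV}{dr}=\mathsf a-c_-y^2+O(\epsilon^2+\epsilon|y|+|y|^3).
\end{equation}
Also $|\chi_s-\chi|\le C(q_b-s)^2$, so that
\begin{equation}\label{eq:gap}
0\le V^+(s)-V(s)\le C(q_b-s)^5 .
\end{equation}

\subsection*{Proof of Theorem \ref{thm:main}}
Here $c_->0$. Fix $s_0<q_d$ close to $q_d$ and let $\epsilon$ be small. By \eqref{eq:outer}, every critical point of $V$ in $[s_0,q_b]$ has $y=-\sqrt{\mathsf a/c_-}+O(\epsilon)$. At such points $d^2V/dr^2=-c_-y+O(\epsilon)>0$. So there is exactly one, namely $s_*$, and
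\[
V(q_b)-V(s_*)=\frac{\mathsf a^{3/2}}{3\sqrt{c_-}}+O(\epsilon^2).
\]
Together with \eqref{eq:inner} this gives \eqref{eq:B}, and shows that $s_*$ minimizes $V$ on $[s_0,q_+]$.

By \eqref{eq:outer}, $V(s_0)-V(q_b)$ is bounded below by a positive constant as $\epsilon\to0$. Thus $V(s_0)>U$ and $B_+\le B(\beta)$. By \eqref{eq:gap}, $B_-\ge U-V^+(s_*)\ge B(\beta)-C\epsilon^{5/2}$. In the concave case $\chi_{s_*}=\chi$, and so $B_-\ge B(\beta)$. Theorem \ref{thm:sandwich} now gives \eqref{eq:cutoff}.\qed

\subsection*{Proof of Theorem \ref{thm:pure}}
Every $\beta\in(\beta_d,\beta_c)$ is regular and $B_->0$, which gives the first claim.

We have $\beta_d^2=(p-1)^{p-1}/(p(p-2)^{p-2})$. On $[q_a,q_b]$ we have $r^2=s(p-2)/(p-1)$, and \eqref{eq:dV} becomes $dV/dr=(1-\beta_d/\beta)\,\xi'(r)$. By \eqref{eq:inner} and \eqref{eq:gap}, $V^+(q_b-y)\le U-c\epsilon y+Cy^5$ for small $y>0$. Taking $y$ to be a small multiple of $\epsilon^{1/4}$ gives $B_-\ge c\epsilon^{5/4}$.

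For the upper bound, first let $\beta=\beta_d$. Then $V$ is constant on $[q_a,q_d]$. For $s<q_a$ put $w=(1-s)\sqrt{\xi''(s)}<1$. Then
\[
\frac{\chi(s)\xi'(r)}{r}=w\Big(\frac{p-1-w^2}{p-2}\Big)^{(p-2)/2}<1,
\]
because the middle expression increases on $[0,1]$ and equals $1$ at $w=1$. So $V$ is strictly decreasing on $(0,q_a)$. Fix $s_0\in(0,q_a)$. On $[s_0,q_+]$, $V$ is uniformly Lipschitz in $\beta$. With \eqref{eq:inner}, this shows that $V(s_0)>U$ and $\min_{[s_0,q_+]}V\ge U-C\epsilon$ for small $\epsilon$. Thus $B_+\le C\epsilon$.\qed

\section{Auxiliary results and the proof of Theorem \ref{thm:sandwich}}\label{sec:aux}

From now on $\beta$ is regular. The first lemma bounds the Franz--Parisi potential from above.

\begin{lem}\label{lem:FP}
Let $\eta>0$.
\begin{enumerate}
\item Let $h\ge0$, $\theta=\sqrt h\,\sigma+g$ and $r_1\in(0,1)$. The following event is typical:
\[
\frac1N\log\int_{|R(x,\sigma)|\ge r_1}e^{H(x)+\sqrt h\langle\theta,x\rangle}dx\le\max_{[r_1,1)}U_h+\eta .
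\]
\item Let $(r,F)$ be either $(q_-,U_0(q_-))$ or $(r(s),V^+(s))$ with $s\in[q_a,q_b]$. For small $\delta>0$, the following event is typical:
\[
\frac1N\log\int_{|R(x,\sigma)-r|\le\delta}e^{H(x)}dx\le F+\eta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\xi_h(q)=\xi(q)+hq$. Under $\bar\P$ and given $\sigma$, the field $H(x)+\sqrt h\langle\theta,x\rangle$ is Gaussian, with mean $N\xi_h(R(x,\sigma))$ and covariance $N\xi_h(R)$. Restrict it to the subsphere $\{R(x,\sigma)=r\}$. Up to its mean and a random constant of order $\sqrt N$, it is a spherical model with mixture $\xi_h(r^2+(1-r^2)\,\cdot\,)-\xi_h(r^2)$.

Apply \eqref{eq:CS} and use the overlap on $\SN$ as the variable of integration. This change of variable absorbs the volume term $\frac12\log(1-r^2)$. Choose $\kappa$ constant on $[r^2,s]$. The free energy at overlap $r$ is then at most
\[
\xi_h(r)+\frac12\Big[\kappa(s)\xi_h'(s)+\frac{s-r^2}{\kappa(s)}+\int_s^1\kappa\,\xi''\,dq+\int_s^{\hat q}\frac{dq}\kappa+\log(1-\hat q)\Big].
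\]
With $s=\hat q=|r|$ and $\kappa=1-q$ on $[s,1]$, this is at most $U_h(|r|)$.

Now let $h=0$, $r=r(s)$ and $\hat q=q_b$, and take $\kappa=\chi_s$ on $[s,q_b]$. This choice is allowed, since $\chi_s$ is non-increasing and $\chi_s\le1-q$, with equality at $q_b$. As $\chi_s(s)=\chi(s)$, the bound equals $V^+(s)$.

Gaussian concentration turns these bounds into typical events. By \eqref{eq:bounded} they extend from subspheres to thin bands. In part (1) we cover the domain by finitely many bands and two small caps, and the caps contribute negligibly because of their volume.
\end{proof}

The second lemma provides random points with prescribed energy and entropy. Call $\alpha=(r,a,s)$ \emph{admissible} if $r>0$, $a\ge0$, $q_0:=r^2+a^2<s<1$, and $(s-q_0)\xi''(s)\le\xi'(s)$. Define
\begin{align*}
\mathcal E(\alpha)&=\xi(r)+\sqrt{(s-q_0)\xi'(s)}+\int_s^1\chi\,\xi''\,dq,\\
\mathcal S(\alpha)&=\frac12\log(1-s)-\int_s^1\frac{\chi^2\xi''}{2(1-q)}\,dq .
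\end{align*}

\begin{lem}\label{lem:points}
Let $\mathcal A$ be a compact set of admissible triples and let $\eta>0$. There are $\Lambda<\infty$, points $x_\alpha\in\SN$ and typical events $E_\alpha$, for $\alpha\in\mathcal A$, which are functions of $(H,\sigma,g)$ and of finitely many further independent Gaussian vectors, such that:
\begin{enumerate}
\item on $E_\alpha$, each of $|H(x_\alpha)/N-\mathcal E(\alpha)|$, $|R(x_\alpha,\sigma)-r|$ and $|R(x_\alpha,g)-a|$ is at most $\eta$;
\item $\P(x_\alpha\in dx,\ E_\alpha\,|\,H,\sigma,g)\le e^{-N(\mathcal S(\alpha)-\eta)}dx$;
\item on $E_\alpha\cap E_{\alpha'}$, $\|x_\alpha-x_{\alpha'}\|\le\Lambda|\alpha-\alpha'|^{1/2}$.
\end{enumerate}
\end{lem}

The proof is given in Section \ref{sec:points}. We will use two curves of triples. For $q\in[q_+,1)$ let $h(q)=q/(1-q)-\xi'(q)$. By (W), $h$ is increasing, and $h(q_+)=0$. Set
\[
\alpha^{\rm in}(q)=\big(q,\,(1-q)\sqrt{h(q)},\,q\big),\quad q\in[q_+,1),\qquad\alpha^{\rm out}(s)=(r(s),0,s),\quad s\in(0,q_+].
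\]
On both curves $s-q_0=\chi(s)^2\xi'(s)$, so the triples are admissible. The curves meet at $q_+$. Integration by parts gives
\begin{equation}\label{eq:curves}
\mathcal E(\alpha^{\rm in}(q))=\xi(1),\qquad\mathcal S(\alpha^{\rm in}(q))=U_{h(q)}(q)-\xi(1)-h(q),\qquad(\mathcal E+\mathcal S)(\alpha^{\rm out}(s))=V(s).
\end{equation}

Apply Lemma \ref{lem:points} at $\alpha^{\rm out}(q_+)$. By Markov's inequality, the event $\P(E_\alpha|H,\sigma)\ge\frac12$ is typical. By parts (1) and (2), for every $\eta>0$ it is therefore typical that
\begin{equation}\label{eq:state}
\int_{|R(x,\sigma)-q_+|\le\eta}e^{H(x)}dx\ge e^{N(U-\eta)} .
\end{equation}

\subsection{Proof of Theorem \ref{thm:sandwich}, assuming Propositions \ref{prop:plateau} and \ref{prop:transport} and Lemma \ref{lem:points}}

Let $b>B_+$. Apply Proposition \ref{prop:transport} with $B_+<b_1<b_2=b$. Together with Proposition \ref{prop:plateau}, it shows that $R_{01}\to0$ in probability. Hence $C_N(t)=\E[R_{01}|H]\to0$, and $0\le C_N(e^{bN})\le C_N(t)$.

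Now let $0<b<b'<B_-$. Let $(r_*,F)$ be a pair from Lemma \ref{lem:FP}(2) with $F=U-B_-$. Then $0<r_*<q_+$.

\emph{Step 1: the dynamics is trapped for some exponential time.} For a large constant $\kappa$ and $x\in\SN$, define
\[
\mu_x(dy)\propto\exp\{H(y)-\kappa N(r_*-R(x,y))_+\}\,dy,\qquad u(x)=\int y\,\mu_x(dy).
\]
Before normalization, the total mass of $\mu_\sigma$ is at least $e^{N(U-\eta)}$, by \eqref{eq:state}. Overlaps in $[r_*-\delta,r_*]$ contribute at most $e^{N(U-B_-+\eta)}$, and smaller overlaps contribute at most $e^{CN-\kappa\delta N}$. So it is typical that $\mu_\sigma\{R(\sigma,\cdot)<r_*\}\le e^{-cN}$.

For every $x$ we have $|\nabla u(x)|\le2\kappa N\mu_x\{R(x,\cdot)<r_*\}$. By \eqref{eq:transfer}, there is $c_0>0$ such that $\int|\nabla u|^2dG\le e^{-c_0N}$ w.h.p. Take $t$ from Proposition \ref{prop:transport} with $b_2<\min\{b,c_0\}$. Then
\[
\E\big[|u(\sigma^1)-u(\sigma^0)|^2\,\big|\,H\big]\le2t\int|\nabla u|^2dG\to0 .
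\]
Since $R(\sigma^i,u(\sigma^i))\ge r_*-o(1)$, the vector $v=u(\sigma^0)$ satisfies $R(\sigma^i,v)\ge r_*-o(1)$ for $i=1,2$. By Proposition \ref{prop:plateau}(2), the numbers $R(\sigma^1,\be)$ and $R(\sigma^2,\be)$ have the same sign and are bounded away from $0$, w.h.p. Hence $\P(A)\to1$ and $R_{12}=Q+o(1)$. By Proposition \ref{prop:plateau}(1), also $R_{01}=Q+o(1)$.

\emph{Step 2: the dynamics is trapped up to time $e^{b'N}$.} Let $(\sigma_s)$ be the stationary process, with $\sigma_0=\sigma^0$ and $\sigma_t=\sigma^1$. By Proposition \ref{prop:transport}(1), $\sigma_t$ has free energy at least $U-\eta$ on an event $E$, determined by time $t$, with $\P(E)\to1$. The measure $e^Hdx$ is invariant, so the same holds for $\sigma_s$ for all $s\ge t$. We may include in $E$ the events of Lemma \ref{lem:FP}(2) for $\sigma^0$. Then, for all $s\ge t$,
\begin{align}
\P\big(E\cap\{|R(\sigma_0,\sigma_s)-q_-|\le\delta\}\big)&\le e^{-N(U-U_0(q_-)-2\eta)},\label{eq:notqminus}\\
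\P\big(E\cap\{|R(\sigma_0,\sigma_s)-r_*|\le\delta\}\big)&\le e^{-N(B_--2\eta)}.\label{eq:slab}
\end{align}
Choose $\eta$ so small that the first bound tends to $0$ and $b'<B_--2\eta$. By \eqref{eq:notqminus} and Proposition \ref{prop:plateau}(3), $R(\sigma_0,\sigma_t)\to q_+$.

By \eqref{eq:bounded}, the process $R(\sigma_0,\sigma_s)$ has bounded drift, and its quadratic variation grows at rate at most $2/N$. So, for a small constant $\ell$, it moves by more than $\delta$ during a given time interval of length $\ell$ with probability at most $2e^{-\delta^2N/(16\ell)}\le e^{-B_-N}$. Combine this with \eqref{eq:slab} on a grid of mesh $\ell$. We conclude that w.h.p.\ $R(\sigma_0,\sigma_s)>r_*$ for all $s\in[t,e^{b'N}]$.

\emph{Step 3: the height of the plateau.} Take a plateau sequence $t'\in[e^{bN},e^{b'N}]$. By Step 2, Proposition \ref{prop:plateau} and \eqref{eq:notqminus}, $R(\sigma_0,\sigma_{t'})\to q_+$. So both $C_N(t)$ and $C_N(t')$ tend to $q_+$ in probability, and $C_N(e^{bN})$ lies between them.\qed

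\section{Proof of Proposition \ref{prop:plateau}}\label{sec:plateau}

Write $\langle f\rangle=\int f\,dG$ and $\mathcal D(f)=\langle|\nabla f|^2\rangle$. Let $\mathcal K=(1-tL)^{-1}$, which is a reversible Markov kernel. By \eqref{eq:plateau} and the spectral theorem, for every $k$,
\begin{equation}\label{eq:spectral}
\E\langle|\mathcal K\Phi_k-P_t\Phi_k|^2\rangle\to0,\qquad t\,\E\,\mathcal D(\mathcal K\Phi_k)\to0,\qquad\E R_{01}^k-\E R_{12}^k\to0 .
\end{equation}
The last limit shows that the laws of $R_{01}$ and $R_{12}$ have the same limits.

Under $\P$, the variable $H_p(\sigma)/N$ tends to $a_p$ in probability, hence in $L^1$. Gaussian integration by parts gives $\E\langle H_p\rangle/N=a_p(1-\E|\langle\Phi_p\rangle|^2)$. So
\begin{equation}\label{eq:indep}
\E|\langle\Phi_p\rangle|^2\to0\quad\text{whenever }a_p>0 .
\end{equation}

\subsection*{An integration by parts formula}
The function $\mathcal Kf$ is characterized by the identity $\int(w\,\mathcal Kf+t\nabla w\cdot\nabla\mathcal Kf)e^Hdx=\int wfe^Hdx$ for all $w$. Differentiate this identity in $H$, in the direction of a polynomial $\psi$, and take $w=\mathcal Kf'$. We find that the derivative of $\langle f'\,\mathcal Kf\rangle$ is
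\begin{equation}\label{eq:deriv}
\langle\psi f'\mathcal Kf\rangle+\langle\psi f\mathcal Kf'\rangle-\langle\psi\,\mathcal Kf\,\mathcal Kf'\rangle-t\langle\psi\,\nabla\mathcal Kf\cdot\nabla\mathcal Kf'\rangle-\langle\psi\rangle\langle f'\mathcal Kf\rangle .
\end{equation}

Let $X(x,y)$ be a polynomial in $x,y$ that is linear in the couplings. Suppose that $\Gamma(x,y,z)=\E[X(x,y)H(z)]$ is a fixed linear combination of terms $R(x,z)^iR(y,z)^j$ with $a_{i+j}>0$. Let $(x,y)$ have law $G(dx)\mathcal K(x,dy)$. We claim that, for every $k\ge0$,
\begin{equation}\label{eq:ibp}
\begin{split}
\E\big[X(x,y)R(x,y)^k\big]={}&\E\big[\big(\Gamma(\sigma^1,\sigma^2,\sigma^1)+\Gamma(\sigma^1,\sigma^2,\sigma^2)\big)R_{12}^k\big]\\
&-\E\big[\Gamma(\sigma^1,\sigma^2,\sigma^0)R_{12}^k\big]+o(1).
\end{split}
\end{equation}

To see this, integrate by parts in the couplings and use \eqref{eq:deriv}. The monomial $R(x,z)^iR(y,z)^jR(x,y)^k$ is a contraction of $\Phi_{i+k}(x)$, $\Phi_{j+k}(y)$ and $\Phi_{i+j}(z)$. Such a contraction is bounded by the product of the norms of its three arguments. The fourth term of \eqref{eq:deriv} therefore contributes at most $t\,\E\sqrt{\mathcal D(\mathcal K\Phi_{i+k})\mathcal D(\mathcal K\Phi_{j+k})}$, and the fifth at most $\E|\langle\Phi_{i+j}\rangle|$. Both vanish, by \eqref{eq:spectral} and \eqref{eq:indep}. In the first three terms, \eqref{eq:spectral} allows us to replace $\mathcal K$ by $P_t$. This gives \eqref{eq:ibp}.

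\subsection*{Concentration of the overlaps}
Let $a_p>0$. Take $X=H_p(x)/N$, so that $\Gamma=a_pR(x,z)^p$, and take $k=p$. The left-hand side of \eqref{eq:ibp} is $a_p\E R_{12}^p+o(1)$. We obtain $\E R_{12}^{2p}=\E R_{01}^pR_{12}^p+o(1)$. With \eqref{eq:spectral} this gives
\begin{equation}\label{eq:GG}
\E\big(R_{12}^p-R_{01}^p\big)^2\to0,
\end{equation}
and the same holds with $R_{02}$. Since $R_{01}$ and $R_{02}$ are independent given $\cG$, the three squared overlaps concentrate at a common $\cG$-measurable value. Let $M=\E[\Phi_2(\sigma^1)|\cG]$ and $Q=|M|$. Then $Q^2=\E[R_{12}^2|\cG]$, and $|R_{ij}|=Q+o(1)$ for $i\ne j$.

The squared norm of the conditional covariance of $\Phi_2(\sigma^1)$ is at most $\operatorname{Var}(R_{12}^2|\cG)$, which tends to $0$. So every $\cG$-measurable quadratic form in $\sigma^1/\sqrt N$ of bounded norm concentrates at its conditional mean.

Let $\mu_1\ge\mu_2$ be the top eigenvalues of $M$, with orthogonal eigenvectors $\be,\be'\in\SN$. Then
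\[
R(\sigma^1,\be)^2=\mu_1+o(1),\qquad R(\sigma^1,\be')^2=\mu_2+o(1),\qquad R(\sigma^1,\be)R(\sigma^1,\be')=o(1).
\]
Hence $\mu_2\to0$. As $M$ has trace $1$, we have $\mu_1^2\le Q^2\le\mu_1^2+\mu_2$. This proves (1). For $v$ as in (2), the conditional second moment of $R(\sigma^1,v-R(\be,v)\be)$ is at most $\mu_2$, which proves (2).

By (2), $R_{01}R_{02}R_{12}$ is a square up to $o(1)$. Thus
\begin{equation}\label{eq:triple}
R_{01}R_{02}R_{12}=Q^3+o(1).
\end{equation}

\subsection*{The plateau equation}
Take $X=R(y,DH(x))$, so that $\Gamma=R(y,z)\xi'(R(x,z))$. Write $R=R(x,y)$ and $w=R^{k+1}/(k+1)$. Splitting $DH$ into its radial and tangential parts gives
\[
XR^k=R^{k+1}R(x,DH(x))+L_xw-\Delta_xw .
\]
Here $R(x,DH(x))=\sum_ppH_p(x)/N\to\xi'(1)$ in $L^1$, and $\Delta_xw=-R^{k+1}+O(1/N)$. Also $|\E L_xw|\le|\E\langle L\Phi_{k+1}\cdot\mathcal K\Phi_{k+1}\rangle|\le1/t$. So the left-hand side of \eqref{eq:ibp} is $(1+\xi'(1))\E R_{12}^{k+1}+o(1)$, and we obtain
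\begin{equation}\label{eq:ward}
\E\big[R_{12}^k\big(R_{12}-\xi'(R_{12})+R_{02}\,\xi'(R_{01})\big)\big]\to0 .
\end{equation}

Let $k$ be odd. If $\xi$ is even, then $\xi'$ is odd and \eqref{eq:triple} determines all signs in \eqref{eq:ward}. Otherwise \eqref{eq:GG} holds with an odd $p$, and with \eqref{eq:triple} it shows that all three overlaps are $Q+o(1)$. In both cases
\[
\E\big[Q^k\big(Q-(1-Q)\xi'(Q)\big)\big]\to0\quad\text{for all odd }k .
\]
Polynomials in $Q^2$ are dense in $C[0,1]$. So every limit law of $Q$ is supported on the solutions of $q=(1-q)\xi'(q)$, which proves (3).\qed

\section{Proof of Proposition \ref{prop:transport}}\label{sec:transport}

Throughout this section $\sigma=\sigma^1$. Given $H$ it is a sample from $G$, and given $\cG$ it has density $\pi$. The vector $g$ and the Gaussian vectors of Lemma \ref{lem:points} are independent of $(\cG,\sigma)$. The number $\eta>0$ is small, and the constants $C$ do not depend on it.

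\subsection{The choice of $t$}
Let $p_s(x,\cdot)$ be the density of $P_s(x,\cdot)$ with respect to $G$. The averaged entropy $\E\iint p_s\log p_s\,dG\,dG$ is non-negative, and its derivative is $-4\,\E\,\mathcal D(\sqrt{p_s(\sigma^0,\cdot)})$. By the appendix it is at most $CN$ at $s=1$.

Take a plateau sequence $t_0$ whose exponent lies strictly between $b_1$ and $b_2$. There is then $t\in[t_0,2t_0]$ with $\E\,\mathcal D(\sqrt{p_t(\sigma^0,\cdot)})\le CN/t_0$, and $t$ is again a plateau sequence. Put $\phi=\sqrt{p_t(\sigma^0,\cdot)/Z}$. Then $\pi=\phi^2e^H$ and, w.h.p.,
\begin{equation}\label{eq:fisher}
\int\phi^2e^Hdx=1,\qquad\int|\nabla\phi|^2e^Hdx\le e^{-b_1N},\qquad\phi\le e^{CN}.
\end{equation}

\subsection{A lower bound on conditional densities}
Fix $q\in[q_+,1)$. Write $h=h(q)$, $\mathcal S=\mathcal S(\alpha^{\rm in}(q))$ and $\theta=\sqrt h\,\sigma+g$. Let $n(\theta|x)$ be the density of $\sqrt h\,x+g$, and let $n(\theta)=\int n(\theta|x)\pi(x)dx$. The density of $\sigma$ given $(\cG,\theta)$ is $\pi_\theta(x)=\pi(x)n(\theta|x)/n(\theta)$.

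\begin{lem}\label{lem:posterior}
W.h.p.\ on $A$, $\pi_\theta(\sigma)\ge e^{-N(\mathcal S+3\eta)}$.
\end{lem}

\begin{proof}
Choose $r_1<q_-$ such that $U_0\le U$ on $[r_1,q_+]$. On $[q_+,1)$ we have $2U_h'(r)=h-h(r)$. So the maximum of $U_h$ on $[r_1,1)$ is $U_h(q)$.

Let $\sigma_0=\sigma$, and let $\sigma_1,\dots,\sigma_N$ be further conditionally independent samples from $\pi_\theta$. These points are exchangeable, and each triple $(H,\sigma_i,\theta)$ has the law of $(H,\sigma,\theta)$. For $i\ge1$ consider the probability density
\[
\rho_i(x)=Z_i^{-1}e^{H(x)+\sqrt h\langle\theta,x\rangle}\mathbf 1\{|R(x,\sigma_i)|\ge r_1\}.
\]
By Lemma \ref{lem:FP}(1) and \eqref{eq:transfer}, w.h.p.\ $Z_i\le e^{N(U_h(q)+\eta)}$ for all $i$. Given $(\cG,\theta,\sigma_i)$, the point $\sigma$ has density $\pi_\theta$. So the event $\pi_\theta(\sigma)<e^{-\eta N}\rho_i(\sigma)$ has probability at most $e^{-\eta N}$. Moreover, w.h.p.\ $H(\sigma)+\sqrt h\langle\theta,\sigma\rangle\ge N(\xi(1)+h-\eta)$. By \eqref{eq:curves}, it remains to show that w.h.p.\ on $A$ we have $|R(\sigma,\sigma_i)|\ge r_1$ for some $i\ge1$.

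Let $\delta=(q_--r_1)/2$. Call an index $i$ isolated if $R(\sigma_i,\be)^2\ge r_1+\delta$ and $|R(\sigma_i,\sigma_j)|<r_1$ for all $j\neq i$. Suppose that $k$ indices are isolated, and sum the corresponding points with the signs of $R(\sigma_i,\be)$. Computing the norm of the sum gives $k^2(r_1+\delta)\le k+k^2r_1$, so $k\le1/\delta$. By exchangeability, $0$ is isolated with probability at most $1/(\delta N)$. Finally, by Proposition \ref{prop:plateau}, $R(\sigma,\be)^2\ge r_1+\delta$ w.h.p.\ on $A$.
\end{proof}

Define $F=-\frac2N\log\phi(\sigma)$. Since $\frac1N\log\pi(\sigma)=\xi(1)-F+o(1)$, part (1) of the proposition says that $F\to U$ on $A$. Lemma \ref{lem:posterior} with $q=q_+$, together with \eqref{eq:fisher}, gives
\begin{equation}\label{eq:Frange}
-C\le F\le U+4\eta\quad\text{w.h.p.\ on }A .
\end{equation}
We may therefore cover $A$, up to a negligible event, by finitely many events
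\[
A_f=A\cap\{|F-f|\le\eta\},\qquad f\le U+4\eta .
\]
By definition, $\sigma$ has free energy at least $f-\eta$ on $A_f$.

\subsection{The chain}
Choose $\bar q\in(q_+,1)$ with $1-\bar q\le\eta^4/16$, and let $s_0\in(0,q_+]$. Apply Lemma \ref{lem:points} to the curve formed by $\alpha^{\rm in}([q_+,\bar q])$ and $\alpha^{\rm out}([s_0,q_+])$, with accuracy $\eta^4/(16+16h(\bar q))$. Then choose a fine finite grid on this curve, running from $\alpha^{\rm in}(\bar q)$ to $\alpha^{\rm out}(s_0)$. We obtain points
\[
X_0=\sigma,\ X_1,\ \dots,\ X_J,\qquad\|X_{j+1}-X_j\|\le\eta^2/2\quad\text{w.h.p.},
\]
where $J$ does not depend on $N$.

\begin{lem}\label{lem:chain}
There is an event $A_f'$ with $\P(A_f\setminus A_f')\to0$ on which the following hold. Each point $x_{\alpha^{\rm in}(q)}$ of the chain has free energy at least $f-C\eta$. Each point $x_{\alpha^{\rm out}(s)}$ of the chain has free energy at least $V(s)-2\eta$.
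\end{lem}

\begin{proof}
The second claim follows from \eqref{eq:curves} and Lemma \ref{lem:points}(1),(2), by averaging over $\sigma$ and $g$.

For the first claim, let $x=x_{\alpha^{\rm in}(q)}$. By Lemma \ref{lem:posterior}, w.h.p.\ on $A_f$,
\[
n(\theta)=\frac{\pi(\sigma)n(\theta|\sigma)}{\pi_\theta(\sigma)}\le e^{N(\xi(1)-f+\mathcal S+C\eta)}n(\theta|\sigma).
\]
Up to an error $C\eta$, we have $\sqrt hR(\theta,x)=hq+h(1-q)=h$, and also $\sqrt hR(\theta,\sigma)=h$. So $n(\theta|\sigma)\le e^{C\eta N}n(\theta|x)$. Hence, w.h.p.\ on $A_f$,
\begin{equation}\label{eq:ntheta}
n(\theta)\le e^{N(\xi(1)-f+\mathcal S+C\eta)}n(\theta|x),\qquad H(x)\ge N(\xi(1)-\eta).
\end{equation}
Let $A_f'$ be the part of $A_f$ on which all the events $E_\alpha$ of the chain occur and \eqref{eq:ntheta} holds at all grid values of $q$.

By Lemma \ref{lem:points}(2), the joint density of $(\theta,x)$ on $A_f'$, given $\cG$, is at most $n(\theta)e^{-N(\mathcal S-\eta)}$. It vanishes unless \eqref{eq:ntheta} holds. It is therefore at most $e^{H(x)-N(f-C\eta)}n(\theta|x)$. Integrating over $\theta$ completes the proof.
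\end{proof}

\subsection{Transport along the chain}
Let $\bar\phi(x)$ be the average of $\phi$ over the cap of angular radius $\eta$ centered at $x$. Set
\[
\operatorname{osc}(x)=|\bar\phi(x)-\phi(x)|+\sup_{\|x'-x\|\le\eta^2/2}|\bar\phi(x')-\bar\phi(x)| .
\]

\begin{lem}\label{lem:osc}
Under \eqref{eq:bounded}, for large $N$,
\[
\int\operatorname{osc}^2e^Hdx\le e^{C\eta N}\int|\nabla\phi|^2e^Hdx,\qquad\int\bar\phi^2e^Hdx\le e^{C\eta N}\int\phi^2e^Hdx .
\]
\end{lem}

\begin{proof}
The function $H$ varies by at most $C\eta N$ on a cap of angular radius $2\eta$. The second inequality follows from this, Jensen's inequality and the symmetry of the averaging kernel.

For the term $|\bar\phi-\phi|$, write $\phi(y)-\phi(x)$ as the integral of the derivative of $\phi$ along the geodesic from $x$ to $y$. Then use the Cauchy--Schwarz inequality and the invariance of the uniform measure under the geodesic flow.

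For the other term, rotate $x$ to $x'$ in the plane that they span. The cap moves with $x$, and it stays inside the cap $B_x$ of angular radius $\eta+\eta^2$ centered at $x$. The ratio of the volumes of the two caps is at most $(1+\eta)^N$. Differentiating along the rotation gives
\[
|\bar\phi(x')-\bar\phi(x)|^2\le N(1+\eta)^N\frac1{\operatorname{vol}B_x}\int_{B_x}|\nabla\phi|^2dy .
\]
Now integrate against $e^{H(x)}dx$ as before.
\end{proof}

Suppose that a point $X$ has free energy at least $f'$ on $A_f'$. By \eqref{eq:fisher}, Lemma \ref{lem:osc} and Markov's inequality, w.h.p.\ on $A_f'$,
\begin{equation}\label{eq:markov}
\operatorname{osc}(X)^2\le e^{-N(f'+b_1-C\eta)},\qquad\bar\phi(X)^2\le e^{-N(f'-C\eta)} .
\end{equation}

Assume now that $\min_{[s_0,q_+]}V>U-b_1$, and let $\eta$ be small compared with the gap in this inequality. Since $f\le U+4\eta$, Lemma \ref{lem:chain} and \eqref{eq:markov} show that every $\operatorname{osc}(X_j)$ is exponentially smaller than $e^{-N(f+\eta)/2}\le\phi(\sigma)$. Summing along the chain gives
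\[
\bar\phi(X_J)\ge\tfrac12\phi(\sigma)\ge\tfrac12e^{-N(f+\eta)/2}\quad\text{w.h.p.\ on }A_f .
\]
The point $X_J$ has free energy at least $V(s_0)-2\eta$. Comparing with the second bound in \eqref{eq:markov}, we conclude that
\begin{equation}\label{eq:conclusion}
\P(A_f)\to0\quad\text{whenever }f<V(s_0)-C\eta .
\end{equation}

The choice $s_0=q_+$ is always allowed, and $V(q_+)=U$. With \eqref{eq:Frange} it gives $|F-U|\le C\eta$ w.h.p.\ on $A$, which is part (1). If $b_1>B_+$, we can choose $s_0$ with $V(s_0)>U$ and $\min_{[s_0,q_+]}V>U-b_1$. For small $\eta$, \eqref{eq:conclusion} then applies to every $f\le U+4\eta$. This proves part (2).\qed

\section{Proof of Lemma \ref{lem:points}}\label{sec:points}

In this section $\approx$ means that, for every fixed tolerance, equality up to that tolerance is a typical event.

\subsection{A general scheme}
Fix $r>0$, $a\ge0$, numbers $r^2+a^2=q_0<q_1<\dots<q_n<1$, and weights $w_0,\dots,w_{n-1}\in[0,1]$. Write
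\[
\delta_k=q_{k+1}-q_k,\qquad\delta_k'=\xi'(q_k)-\xi'(q_{k-1}),
\]
with the convention $\xi'(q_{-1})=0$. Let $g_1,\dots,g_{n+1}$ be independent standard Gaussian vectors.

Let $\hat g$ be the component of $g$ orthogonal to $\sigma$, scaled so that $\|\hat g\|=1$. Set $y_0=r\sigma+a\hat g$. Given $y_0,\dots,y_k$, let
\[
W_k=\operatorname{span}\{\sigma,g,g_1,\dots,g_k,DH(y_0),\dots,DH(y_{k-1})\},
\]
and let $u_k$ be the component of $DH(y_k)$ orthogonal to $W_k$. Let $\hat g_{k+1}$ be the normalized component of $g_{k+1}$ orthogonal to $W_k$ and $u_k$. Define
\[
y_{k+1}=y_k+\sqrt{\delta_k}\Big(w_k\frac{u_k}{\|u_k\|}+\sqrt{1-w_k^2}\,\hat g_{k+1}\Big).
\]
Then $y_k\in W_k$ and $R(y_j,y_k)=q_{\min\{j,k\}}$. Finally set
\[
y=y_n+\sqrt{1-q_n}\,g_{n+1},\qquad x=y/\|y\| .
\]
Clearly $\|y\|\approx1$, $R(x,\sigma)\approx r$ and $R(x,g)\approx a$.

\emph{Energy.} We work under $\bar\P$. The planted term in \eqref{eq:planted} equals $N\xi(r)$ at every $y_k$, and its gradient is a multiple of $\sigma$. For a fixed subspace $W$, with $v\in W$ and $z\perp W$, decompose
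\[
H'(v+z)=H'(v)+\langle\ell(v),z\rangle+H''(v,z),
\]
where $\ell(v)\in W^\perp$ and $H''$ collects the terms of degree at least $2$ in $z$. The three parts are independent. The coordinates of $\ell$ are independent centered Gaussian fields with covariance $\xi'(R)$.

Condition on the vectors that span $W_k$. Each point $y_j$ is determined by the vectors revealed before $DH(y_j)$. So this amounts to conditioning $H'$ on the values of $DH'(y_j)$, $j<k$, at fixed points. With $W=W_k$, these constraints do not involve $H''$, and they involve $\ell$ only through $\ell(y_j)=0$ for $j<k$.

The covariance of $\ell(y_i)$ and $\ell(y_j)$ is $\xi'(q_{\min\{i,j\}})$, which is that of a process with independent increments. So $u_k=\ell(y_k)$ is conditionally a centered isotropic Gaussian vector in $W_k^\perp$, with variance $\delta_k'$ per coordinate. In particular $\|u_k\|^2\approx\delta_k'$. The increment $y_{k+1}-y_k$ is conditionally independent of $H''$. Hence $H''(y_k,y_{k+1}-y_k)$ is a centered Gaussian variable with variance at most $N\xi(1)$. Since also $H'(y_0)/N\approx0$,
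\begin{equation}\label{eq:energy}
\frac{H(y_n)}N\approx\xi(r)+\sum_{k<n}w_k\sqrt{\delta_k\delta_k'} .
\end{equation}
By \eqref{eq:bounded}, $H(x)/N$ differs from this by at most $C\sqrt{1-q_n}$.

\emph{Entropy.} Condition on $(H,\sigma,g)$. The vector $y_k$ is a function of $g_1,\dots,g_k$. Later increments are orthogonal to $g_{k+1}$, so
\[
\|y-y_k\|^2\approx1-q_k,\qquad R(g_{k+1},y-y_k)\approx\sqrt{(1-w_k^2)\delta_k} .
\]
Put
\[
m_k=\frac{\sqrt{(1-w_k^2)\delta_k}}{1-q_k},\qquad v_k=1-\frac{(1-w_k^2)\delta_k}{1-q_k}>0 .
\]
Then $\|g_{k+1}-m_k(y-y_k)\|^2\approx v_k$.

For fixed $y$, let $\rho(g_1,\dots,g_n|y)$ be the probability density under which the vectors are drawn in order, with $g_{k+1}$ Gaussian of mean $m_k(y-y_k)$ and covariance $v_kI$. Compare it with the true joint density of $(g_1,\dots,g_n,y)$, which is also a product of Gaussian densities. For any $\eta'>0$, on a typical event, the true density is at most
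\[
(2\pi e)^{-N/2}e^{-N(\mathcal S_n-\eta')}\rho(g_1,\dots,g_n|y),
\]
where
\begin{equation}\label{eq:entropy}
\mathcal S_n=\frac12\log(1-q_n)-\frac12\sum_{k<n}\log v_k=\frac12\log(1-q_0)-\frac12\sum_{k<n}\log\Big(1+\frac{w_k^2\delta_k}{1-q_{k+1}}\Big).
\end{equation}
Now integrate out $g_1,\dots,g_n$, and then the radius of $y$. The shell $|\,\|y\|-1|\le\eta'$ has volume at most $(2\pi e)^{N/2}e^{C\eta'N}$. So, on a typical event, the density of $x$ with respect to $dx$ is at most $e^{-N(\mathcal S_n-C\eta')}$.

\subsection{The choice of parameters}
Let $\alpha=(r,a,s)\in\mathcal A$ and $\kappa^2=(s-q_0)/\xi'(s)$. For $k<n_0$ take
\[
w_k=1,\qquad q_{k+1}=q_0+\kappa^2\xi'(q_k).
\]
The function $q_0+\kappa^2\xi'(q)-q$ is strictly convex and vanishes at $s$. By admissibility its slope there is non-positive. So $s$ is its first zero after $q_0$, and $q_k$ increases to $s$. By Dini's theorem the convergence is uniform on $\mathcal A$. Since $\delta_k=\kappa^2\delta_k'$, these steps contribute $\kappa\xi'(q_{n_0-1})$ to \eqref{eq:energy}, and this tends to $\sqrt{(s-q_0)\xi'(s)}$ as $n_0\to\infty$. Together with the first term of \eqref{eq:entropy}, they contribute $\frac12\log(1-q_{n_0})$ to $\mathcal S_n$.

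Next fix $q_n$ close to $1$, independent of $\alpha$. Space $q_{n_0},\dots,q_n$ equally, and take $w_k=\chi(q_k)\sqrt{\xi''(q_k)}\le1$ for $k\ge n_0$. As $n\to\infty$, the remaining sums in \eqref{eq:energy} and \eqref{eq:entropy} converge, uniformly on $\mathcal A$, to
\[
\int_{q_{n_0}}^{q_n}\chi\,\xi''\,dq\qquad\text{and}\qquad-\int_{q_{n_0}}^{q_n}\frac{\chi^2\xi''}{2(1-q)}\,dq .
\]
Both integrands are bounded. Choosing $n_0$, $q_n$ and $n$ in this order gives parts (1) and (2), with $x_\alpha=x$.

For part (3), use the same Gaussian vectors for all $\alpha$. With $n$ fixed, the numbers $\delta_k$ and $\delta_k'$ are bounded below on $\mathcal A$. All coefficients in the recursion are $\frac12$-H\"older in $\alpha$. Include in $E_\alpha$ the typical events that \eqref{eq:bounded} holds, that the Gaussian vectors have norm $\|\cdot\|$ at most $2$, and that each vector we normalize has at least half of its limiting norm. On $E_\alpha\cap E_{\alpha'}$, each step is then a Lipschitz function of the previous vectors and of the coefficients, with a constant that does not depend on $N$. Part (3) follows by induction on $k$.\qed

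\section{Appendix: a bound on the heat kernel}

We show that, for $s\ge1$,
\[
\sup_{x,y}\log p_s(x,y)\le N+2\sup|H|+\tfrac12\sup|\Delta H| .
\]
The right-hand side has expectation at most $CN$, and it is at most $CN$ under \eqref{eq:bounded}. By the semigroup property it suffices to treat $s=1$.

Conjugation by $e^{H/2}$ turns $L$ into $\Delta-\frac14|\nabla H|^2-\frac12\Delta H$. By the Feynman--Kac formula,
\[
p_1(x,y)\le Z\,e^{-(H(x)+H(y))/2}\,e^{\sup|\Delta H|/2}\,k(x,y),
\]
where $k$ is the kernel of $e^\Delta$ with respect to $dx$. Also $Z\le e^{\sup|H|}$.

The spherical harmonics of degree $j$ have eigenvalue $j(j+N-2)/N\ge j/2$, and their dimension is at most $\binom{N+j-1}{j}$. By symmetry,
\[
k(x,y)\le\operatorname{Tr}e^\Delta\le(1-e^{-1/2})^{-N}\le e^N .
\]
This proves the bound.\qed

\begin{thebibliography}{99}

\bibitem{AC} D. Achlioptas and A. Coja-Oghlan. Algorithmic barriers from phase transitions. \emph{Proc. 49th IEEE FOCS}, 2008.

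\bibitem{ABC} A. Auffinger, G. Ben Arous and J. \v{C}ern\'y. Random matrices and complexity of spin glasses. \emph{Comm. Pure Appl. Math.} 66, 2013.

\bibitem{AES} A. Auffinger, A. El Alaoui and M. Sellke. On the discontinuous breaking of replica symmetry and shattering in mean-field spin glasses. arXiv:2506.02238.

\bibitem{BFP} A. Barrat, S. Franz and G. Parisi. Temperature evolution and bifurcations of metastable states in mean-field spin glasses, with connections with structural glasses. \emph{J. Phys. A} 30, 1997.

\bibitem{BJ} G. Ben Arous and A. Jagannath. Shattering versus metastability in spin glasses. arXiv:2104.08299.

\bibitem{Bolt} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325, 2014.

\bibitem{CFMRZ} P. Charbonneau, G. Folena, E. M. Malatesta, T. Rizzo and F. Zamponi. Rare trajectories in a prototypical mean-field disordered model: insights into landscape and instantons. arXiv:2505.00107.

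\bibitem{Chen} W.-K. Chen. The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 18, 2013.

\bibitem{CHS} A. Crisanti, H. Horner and H.-J. Sommers. The spherical $p$-spin interaction spin-glass model: the dynamics. \emph{Z. Phys. B} 92, 1993.

\bibitem{DS} A. Dembo and E. Subag. Dynamics for spherical spin glasses: Gibbs distributed initial conditions. arXiv:2503.23342.

\bibitem{EMS2} A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.} 49, 2021.

\bibitem{EMS3} A. El Alaoui, A. Montanari and M. Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. \emph{Proc. 63rd IEEE FOCS}, 2022.

\bibitem{EMS1} A. El Alaoui, A. Montanari and M. Sellke. Shattering in pure spherical spin glasses. arXiv:2307.04659.

\bibitem{FP} S. Franz and G. Parisi. Recipes for metastable states in spin glasses. \emph{J. Phys. I France} 5, 1995.

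\bibitem{GGY} R. Gheissari, C. Grant and T. Yu. Mixing times of Langevin dynamics for spiked matrix models. arXiv:2604.20008.

\bibitem{GJ} R. Gheissari and A. Jagannath. On the spectral gap of spherical spin glass dynamics. arXiv:1608.06609.

\bibitem{GG} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31, 1998.

\bibitem{HS} B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. \emph{Proc. 63rd IEEE FOCS}, 2022.

\bibitem{Rizzo} T. Rizzo. Path integral approach unveils the role of complex energy landscape for activated dynamics of glassy systems. arXiv:2012.09556.

\bibitem{RBC} V. Ros, G. Biroli and C. Cammarota. Complexity of energy barriers in mean-field glassy systems. arXiv:1809.05440.

\bibitem{Sub1} E. Subag. The complexity of spherical $p$-spin models: a second moment approach. \emph{Ann. Probab.} 45, 2017.

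\bibitem{Sub2} E. Subag. The geometry of the Gibbs measure of pure spherical spin glasses. \emph{Invent. Math.} 210, 2017.

\bibitem{Sub3} E. Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74, 2021.

\bibitem{SZ} E. Subag and O. Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. \emph{Probab. Theory Related Fields} 168, 2017.

\bibitem{Tal} M. Talagrand. Free energy of the spherical mean field model. \emph{Probab. Theory Related Fields} 134, 2006.

\end{thebibliography}

\end{document}
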